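\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The optimal H\"older exponent for parabolic equations]
{The optimal H\"older exponent\\ for parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the best H\"older exponent in Nash's theorem as a function of the ellipticity ratio $K$. In one space dimension we find it exactly and show that it is attained: it is the anomalous exponent of Barenblatt's equation of elasto-plastic filtration. In the plane we show that it is exponentially small in $\sqrt K$, even for scalar coefficients. Hence Moser's lower bound of 1971 has the right order, and the elliptic exponent $K^{-1/2}$ of Piccinini and Spagnolo does not survive time dependence. We also compute the first-order expansion at $K=1$ in every dimension.
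\end{abstract}
\maketitle

\section{Introduction and the main results}

Fix a dimension $N\geq1$ and a number $K\geq 1$. This paper is about the equation
\begin{equation}\label{eq}
\partial_t w=\dv\big(A(t,x)\nabla w\big),
\end{equation}
where the matrix $A$ is measurable, symmetric, and satisfies
\begin{equation}\label{ell}
|\xi|^2\leq A(t,x)\xi\cdot\xi\leq K|\xi|^2\quad\text{for }\xi\in\R^N.
\end{equation}
By Nash \cite{Nash}, weak solutions are H\"older continuous with an exponent depending only on $N$ and $K$. We ask for the best such exponent. Write $Q_r=(-r^2,0)\times B_r$.

\begin{defn}\label{def_adm}
A number $\beta\in(0,1]$ is \emph{admissible} if there is a constant $C$ such that
\begin{equation}\label{holder}
|w(t,x)-w(t,y)|\leq C\|w\|_{L^\infty(Q_1)}|x-y|^\beta
\quad\text{for }(t,x),(t,y)\in Q_{1/2},
\end{equation}
whenever $A$ satisfies \eqref{ell} and $w$ is a bounded weak solution of \eqref{eq} in $Q_1$. We let $\beta_N(K)$ be the supremum of the admissible numbers. If only scalar coefficients $A=a(t,x)I$ are allowed, we call the supremum $\beta^{sc}_N(K)$.
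\end{defn}

\begin{rem}\label{rem_scale}
After a linear change of time and a covering argument, the bounds $\lambda I\leq A\leq K\lambda I$ give the same admissible numbers for every $\lambda>0$. Adding dummy variables shows that $\beta_N$ and $\beta_N^{sc}$ are non-increasing in $N$.
\end{rem}

For stationary solutions the answer in low dimensions is classical. They are Lipschitz if $N=1$. If $N=2$, Piccinini and Spagnolo \cite{PS} proved that the best exponent is $K^{-1/2}$, and that it is $\frac4\pi\arctan K^{-1/2}$ for scalar coefficients (see Mosconi \cite{Mos} for a discussion of the elliptic problem). For \eqref{eq}, their examples and Moser's Harnack inequality \cite{Moser} give
\begin{equation}\label{gap}
e^{-C\sqrt K}\leq\beta_2(K)\leq K^{-1/2}.
\end{equation}
To our knowledge, it has not been decided which side of \eqref{gap} has the correct order, and the value of $\beta_N(K)$ has not been found for any $N\geq1$ and $K>1$. We settle the first question, and we settle the second for $N=1$.

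\begin{defn}\label{def_pq}
For $0<\beta<1$ and $y\in\R$, put
\[
D(y)=\int_0^\infty\sigma^{-\beta}e^{-(\sigma+y)^2/2}\,d\sigma
\quad\text{and}\quad P(y)=D(y)+D(-y).
\]
Let $p(\beta)$ be the positive zero of $P''$, and let $q(\beta)$ be the positive zero of $D''$. Both exist and are unique by Lemma \ref{lem_infl}.
\end{defn}

Our first theorem gives the exact exponent on the line.

\begin{thm}\label{thm1}
Let $N=1$ and $K>1$. The equation
\begin{equation}\label{root}
p(\beta)=\sqrt K\,q(\beta)
\end{equation}
has exactly one root $\beta\in(0,1)$, and $\beta_1(K)=\beta$. More precisely, the following hold.

$(I)$. The number $\beta$ is admissible. Moreover, the bounded weak solution of \eqref{eq} on $(0,\infty)\times\R$ with bounded initial data $w_0\in C^\beta(\R)$ satisfies
\begin{equation}\label{persist}
[w(t,\cdot)]_{C^\beta(\R)}\leq C(K)\,[w_0]_{C^\beta(\R)}\quad\text{for all }t>0.
\end{equation}

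$(II)$. There are a coefficient with values in $\{1,K\}$ and a weak solution $w$ on $(-\infty,0)\times\R$ such that
\[
|w(t,x)|\leq C\big(|x|+|t|^{1/2}\big)^\beta
\quad\text{and}\quad\lim_{t\uparrow0}w(t,x)=\sgn(x)|x|^\beta.
\]

$(III)$. Let $x_*=0.9241\ldots$ be the maximum point of $e^{-x^2}\int_0^xe^{\sigma^2}d\sigma$. Then
\[
\lim_{K\to\infty}\sqrt K\,\beta_1(K)=\frac{2x_*}{\sqrt\pi}=1.0427\ldots
\]
\end{thm}

So the exponent decays algebraically on the line. The next theorem shows that this fails in every other dimension, and it also describes the regime $K\to1$.

\begin{thm}\label{thm2}
There are constants $C,c>0$, depending only on $N$, with the following properties.

$(I)$. If $N\geq2$, then for all $K\geq1$,
\[
e^{-C\sqrt K}\leq\beta_N(K)\leq e^{-\frac14\sqrt K+CK^{1/4}}
\quad\text{and}\quad
\beta_N(K)\leq\beta_N^{sc}(K)\leq Ce^{-c\sqrt K}.
\]

$(II)$. Let $N\geq1$, let $\gamma$ be the standard Gaussian measure on $\R^N$, and put $c_N=\int|y_1y-e_1|\,d\gamma(y)$. Then
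\[
\Big|\beta_N(K)-1+\frac{c_N}{2}(K-1)\Big|\leq C(K-1)^2\quad\text{for }1\leq K\leq1+c.
\]
\end{thm}

\begin{rem}
The lower bound in part $(I)$ is Moser's. Our contribution is the upper bound in the plane, where by \cite{PS} no stationary example can exist. For $N\geq2$ we do not determine $\beta_N(K)$ itself, nor the best constant in front of $\sqrt K$.
\end{rem}

Theorem \ref{thm1} also gives a sharp Liouville theorem, and the sharp exponent in Kruzhkov's $C^{1,\beta}$ estimate \cite{Kr} for equations in non-divergence form.

\begin{cor}\label{cor}
Let $K>1$, $\beta=\beta_1(K)$, and $1\leq a(t,x)\leq K$.

$(I)$. A weak solution of $w_t=(aw_x)_x$ on $(-\infty,0)\times\R$ with $\|w\|_{L^\infty(Q_R)}=o(R^\beta)$ as $R\to\infty$ is constant. This is false with $O(R^\beta)$.

$(II)$. If $U_t,U_{xx}\in L^2_{loc}(Q_1)$ and $U_t=aU_{xx}$, then
\[
\sup_{-1/4<t<0}[U_x(t,\cdot)]_{C^\beta(B_{1/2})}\leq C(K)\|U_x\|_{L^\infty(Q_1)}.
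\]
This is false with any larger exponent.
\end{cor}

Let us describe the proofs. For Theorem \ref{thm1} we pair the solution with mean-zero test functions and let these evolve by the adjoint equation. This way of proving H\"older estimates is due to Kiselev and Nazarov \cite{KN}, and Choi \cite{Choi} used it to obtain bounds like \eqref{persist} for non-local equations with measurable symmetric kernels. In those works the exponent is a small unspecified number. Here we choose a class of test functions for which nothing is lost. On the line, the primitive $\Phi$ of a test function solves $\Phi_s=a\Phi_{xx}$, so it is a subsolution of Barenblatt's equation
\begin{equation}\label{bar}
\Psi_s=\max\{\Psi_{xx},K\Psi_{xx}\}.
\end{equation}
If $\Phi$ has a single hump, it keeps this shape. A pointwise bound on $\Phi$ then controls the $L^1$ norm and the tails of $\Phi_x$.

For part $(I)$ of Theorem \ref{thm2}, we use a divergence-free drift to push together two shrinking discs on which the solution has opposite signs. Its stream function has size $\sqrt K$. For the one solution that we need, the drift can be absorbed into a symmetric matrix. Part $(II)$ is an energy estimate in similarity variables.

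Several ingredients come from earlier work. The self-similar solutions of \eqref{bar} are due to Barenblatt and Sivashinskii \cite{BS} and to Kamin, Peletier, and V\'azquez \cite{KPV}; see also \cite{AT}, and \cite{AZ} for their role in the study of controlled martingales. We construct the one we need in Section \ref{sec_pre}. For $N=1$ we have $c_1=4/\sqrt{2\pi e}$, which agrees with the expansion of the anomalous exponent in \cite{GMOL}. The preservation of a single hump is a case of Sturm's principle (see Angenent \cite{An}). Singular backward self-similar solutions of related two-phase equations appear in \cite{CS} and \cite{KS}. Building a symmetric matrix from a given gradient and flux is a standard device (see Iwaniec and Sbordone \cite{IS}), and so is the splitting into Hermite modes (see Filippas and Kohn \cite{FK}).

Sections \ref{sec_pre}, \ref{sec_prop}, and \ref{sec_thm1} prove Theorem \ref{thm1}, with part $(I)$ for smooth coefficients. Section \ref{sec_thm2} proves Theorem \ref{thm2} and can be read separately. The Appendix contains the passage to measurable coefficients and the proof of Corollary \ref{cor}.

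\section{Preliminaries and lemmas}\label{sec_pre}

For $g=e^{-(\sigma+y)^2/2}$ we have $g_{yy}+yg_y=-(\sigma g)_\sigma$. An integration by parts in $\sigma$ therefore shows that $D$, and hence $P$, solves
\begin{equation}\label{ode}
f''+yf'+\beta f=0.
\end{equation}
Both functions are positive and tend to $0$ as $y\to+\infty$. Also
\begin{equation}\label{Ddecay}
D'(y)<0\quad\text{and}\quad D(y)\leq D(0)e^{-y^2/2}\quad\text{for }y\geq0.
\end{equation}
The data at the origin satisfy
\begin{equation}\label{data}
P'(0)=0,\qquad-\frac{D'(0)}{D(0)}=\sqrt2\,\frac{\Gamma(1-\beta/2)}{\Gamma((1-\beta)/2)}.
\end{equation}

\begin{lem}\label{lem_infl}
$(I)$. Each of $P''$ and $D''$ has exactly one zero in $(0,\infty)$, where it changes sign from negative to positive. These zeros $p$ and $q$ are continuous in $\beta\in(0,1)$.

$(II)$. As $\beta\to1$, we have $p\to1$ and $q\to1$.

$(III)$. As $\beta\to0$, we have $p\to\sqrt2\,x_*$ and $q/\beta\to\sqrt{\pi/2}$.
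\end{lem}

\begin{proof}
Let $f$ be $P$ or $D$. Then $f''(0)=-\beta f(0)<0$. A positive concave function on a half-line cannot tend to $0$, so $f''$ has a positive zero. At any such zero, \eqref{ode} gives $f'<0$, and its derivative gives $f'''=-(1+\beta)f'>0$. Hence the zero is unique and simple. Continuity follows because $f/f(0)$ depends continuously on $\beta$ in $C^2_{loc}$. This proves $(I)$.

As $\beta\to1$, the quotient in \eqref{data} tends to $0$. Thus $P/P(0)$ and $D/D(0)$ both converge in $C^2_{loc}$ to $e^{-y^2/2}$, whose second derivative changes sign at $y=1$. This proves $(II)$.

As $\beta\to0$, the function $D$ converges in $C^2_{loc}$ to $\int_y^\infty e^{-\sigma^2/2}d\sigma$, which has a positive second derivative for $y>0$. Hence $q\to0$, and
\[
q/\beta=-D(q)/D'(q)\to\sqrt{\pi/2}.
\]
Next, $f=P/P(0)$ tends to $1$ locally uniformly, and \eqref{ode} gives
\[
-\frac{f'(y)}{\beta}=e^{-y^2/2}\int_0^ye^{\sigma^2/2}f(\sigma)\,d\sigma
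\longrightarrow G(y):=e^{-y^2/2}\int_0^ye^{\sigma^2/2}d\sigma
\quad\text{in }C^1_{loc}.
\]
We have $G'=1-yG$, so $G''=-G<0$ at every positive critical point. Thus $G'$ has a single positive zero, the maximum point $\sqrt2\,x_*$, and it changes sign there. It follows that $p\to\sqrt2\,x_*$.
\end{proof}

By Lemma \ref{lem_infl}, the function $p/q$ is continuous, tends to $1$ as $\beta\to1$, and tends to $\infty$ as $\beta\to0$. So \eqref{root} has a root for every $K>1$. Until the end of Section \ref{sec_thm1}, we fix $K>1$ and one such root $\beta$, and constants may depend on them. Define
\[
F(y)=\begin{cases}P(y),&|y|\leq p,\\[2pt]
\dfrac{P(p)}{D(q)}\,D\big(|y|/\sqrt K\big),&|y|>p,\end{cases}
\qquad
a_*(y)=\begin{cases}1,&|y|\leq p,\\K,&|y|>p.\end{cases}
\]

\begin{lem}\label{lem_F}
The function $F$ is positive, even, of class $C^2$, and decreasing on $[0,\infty)$, and $F(y)\leq Ce^{-y^2/(2K)}$. Moreover, for every $a\in[1,K]$,
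\begin{equation}\label{Fineq}
aF''+yF'+\beta F\leq a_*F''+yF'+\beta F=0.
\end{equation}
\end{lem}

\begin{proof}
Away from $\pm p$, the equality in \eqref{Fineq} is \eqref{ode}. By \eqref{root}, $F$ is continuous at $p$, and both one-sided limits of $F''$ vanish there. The equation then shows that both one-sided limits of $F'$ equal $-\beta F(p)/p$. So $F\in C^2$.

By Lemma \ref{lem_infl}, $F''<0$ for $|y|<p$ and $F''>0$ for $|y|>p$. This gives the inequality in \eqref{Fineq}. Monotonicity and decay follow from $F'(0)=0$, concavity on $[0,p]$, and \eqref{Ddecay}.
\end{proof}

We now introduce the test functions. Call $\Phi:\R\to\R$ \emph{unimodal} if
\[
\Phi(x_2)\geq\min\{\Phi(x_1),\Phi(x_3)\}\quad\text{whenever }x_1\leq x_2\leq x_3.
\]
Such a function is non-decreasing to the left of a maximum point and non-increasing to the right of it.

\begin{defn}
Let $r>0$. A function $\varphi$ belongs to $\U_r$, with center $x_0$, if $\varphi=\Phi'$ for a unimodal $\Phi\in C^1(\R)$ with
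\[
0\leq\Phi(x)\leq F\Big(\frac{x-x_0}{r}\Big).
\]
\end{defn}

\begin{lem}\label{lem_pair}
If $\varphi\in\U_r$, then $\|\varphi\|_{L^1}\leq C$, and every bounded $w\in C^\beta(\R)$ satisfies
\[
\Big|\int w\varphi\,dx\Big|\leq Cr^\beta[w]_{C^\beta(\R)}.
\]
\end{lem}

\begin{proof}
On a half-line, the total variation of a non-negative unimodal function is at most twice its supremum. Hence
\[
\int_{|x-x_0|\geq R}|\varphi|\,dx\leq4F(R/r)\quad\text{for }R\geq0.
\]
The case $R=0$ is the first claim. Multiplying by $\beta R^{\beta-1}$ and integrating in $R$, we get $\int|x-x_0|^\beta|\varphi|\,dx\leq Cr^\beta$. Since $\int\varphi\,dx=0$, we may replace $w$ by $w-w(x_0)$, and the second claim follows.
\end{proof}

\section{The main proposition and its proof}\label{sec_prop}

The following proposition describes the evolution of $\U_r$ over any time interval, with no loss in the constant.

\begin{prop}\label{prop}
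Let $a$ be smooth on $[0,T]\times\R$, with bounded derivatives and $1\leq a\leq K$. Let $\varphi_0=\Phi_0'\in\U_r$ have center $x_0$, where $\Phi_0\in C_c^\infty(\R)$. Then
\[
\varphi_s=(a\varphi_x)_x,\qquad\varphi(0)=\varphi_0,
\]
has a smooth solution, rapidly decreasing in $x$, and for $0\leq s\leq T$,
\begin{equation}\label{evol}
\varphi(s)\in\Big(\frac rz\Big)^\beta\U_z\quad\text{with center }x_0,
\qquad z=\sqrt{r^2+2s}.
\end{equation}
If in addition $T\leq1$, $r\leq1/8$, and $\Phi_0$ is supported in $[x_0-r,x_0+r]$, then
\begin{equation}\label{tail}
\int_0^T\!\!\int_{|x-x_0|\geq1/4}\big(\varphi^2+\varphi_x^2\big)\,dx\,ds\leq Cr^{2\beta},
\end{equation}
where $C$ depends only on $K$ and $\beta$.
\end{prop}

\begin{proof}
We may take $x_0=0$. Let $\Phi$ be the bounded solution of
\[
\Phi_s=a\Phi_{xx},\qquad\Phi(0)=\Phi_0.
\]
It is smooth, and all its derivatives decrease rapidly in $x$. The required solution is $\varphi=\Phi_x$.

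\medskip
\textbf{STEP 1.} The pointwise bound.

Put $\Psi(s,x)=(r/z)^\beta F(y)$ with $y=x/z$. Since $dz/ds=1/z$, \eqref{Fineq} gives
\[
\Psi_s-a\Psi_{xx}=-r^\beta z^{-\beta-2}\big(\beta F+yF'+aF''\big)\geq0.
\]
We have $0\leq\Phi_0\leq\Psi(0,\cdot)$, so the maximum principle yields
\begin{equation}\label{barrier}
0\leq\Phi(s,x)\leq(r/z)^\beta F(x/z).
\end{equation}

\textbf{STEP 2.} Unimodality.

For $\epsilon>0$, $s\in[0,T]$, and $x_1\leq x_2\leq x_3$, set
\[
H=\min\{\Phi(s,x_1),\Phi(s,x_3)\}-\Phi(s,x_2)-\epsilon s.
\]
Suppose that $\sup H>0$. By \eqref{barrier}, the supremum is attained at some $(s,x_1,x_2,x_3)$. Here $s>0$, since $\Phi_0$ is unimodal.

Replace $x_1$ and $x_3$ by maximum points of $\Phi(s,\cdot)$ on $(-\infty,x_2]$ and $[x_2,\infty)$. This does not decrease $H$. Since $H>0$, we have $x_1<x_2<x_3$. Thus $x_1$ and $x_3$ are local maxima of $\Phi(s,\cdot)$, and $x_2$ is a local minimum. The equation gives
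\[
\Phi_s(s,x_1)\leq0,\qquad\Phi_s(s,x_3)\leq0,\qquad\Phi_s(s,x_2)\geq0.
\]
Replacing $s$ by $s-h$ then increases $H$ by at least $\epsilon h-o(h)$, a contradiction.

Hence $H\leq0$ for every $\epsilon>0$, and $\Phi(s,\cdot)$ is unimodal. Together with \eqref{barrier}, this proves \eqref{evol}.

\medskip
\textbf{STEP 3.} The estimate away from the center.

Under the additional assumptions, $z\leq2$. By \eqref{barrier} and the Gaussian decay of $F$,
\begin{equation}\label{Phi2}
\int_{|x|\geq1/8}\Phi^2dx\leq r^{2\beta}z^{1-2\beta}\int_{|y|\geq1/(8z)}F^2dy\leq Cr^{2\beta}.
\end{equation}
Take a smooth $\eta$ with values in $[0,1]$, equal to $0$ for $|x|\leq1/8$ and to $1$ for $|x|\geq1/4$. Testing the equation with $\varphi\eta^4$ gives
\begin{equation}\label{en}
\frac{d}{ds}\int\varphi^2\eta^4+\int\varphi_x^2\eta^4\leq C\int\varphi^2\eta^2.
\end{equation}
Also, $\int\varphi^2\eta^2=-\int\Phi\varphi_x\eta^2-2\int\Phi\varphi\eta\eta'$. So Young's inequality and \eqref{Phi2} give, for any $\epsilon>0$,
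\begin{equation}\label{interp}
\int\varphi^2\eta^2\leq\epsilon\int\varphi_x^2\eta^4+C_\epsilon r^{2\beta}.
\end{equation}
Insert \eqref{interp} into \eqref{en} with a small $\epsilon$ and integrate in $s$. Since $\varphi_0\eta=0$, we obtain $\iint\varphi_x^2\eta^4\leq Cr^{2\beta}$. Using \eqref{interp} once more, we get \eqref{tail}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec_thm1}

\begin{proof}[Proof of part $(I)$ for smooth coefficients]
Let $a$ be smooth on $\R^2$, with bounded derivatives and $1\leq a\leq K$. No constant below depends on the derivatives of $a$.

Fix $t_0$ and $x_1<x_2$. Put $r=x_2-x_1$, and let $x_0$ be the midpoint. Let $\zeta_\epsilon$ be a standard mollifier supported in $[-\epsilon,\epsilon]$, with $\epsilon<r/2$. Define $\Phi_0=F(1)\mathbf 1_{[x_1,x_2]}*\zeta_\epsilon$. Then
\[
\varphi_0=\Phi_0'=F(1)\big(\zeta_\epsilon(\cdot-x_1)-\zeta_\epsilon(\cdot-x_2)\big)
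\]
belongs to $\U_r$ with center $x_0$, and $\Phi_0$ is supported in $[x_0-r,x_0+r]$. For continuous $w$,
\begin{equation}\label{limit}
\lim_{\epsilon\to0}\int w(t_0)\varphi_0\,dx=F(1)\big(w(t_0,x_1)-w(t_0,x_2)\big).
\end{equation}
Let $\varphi$ be given by Proposition \ref{prop} for the coefficient $a(t_0-s,x)$.

Suppose first that $w$ is the bounded solution of the Cauchy problem and $t_0>0$. Then $\int w(t)\varphi(t_0-t)\,dx$ does not depend on $t$. By \eqref{evol} and Lemma \ref{lem_pair},
\[
\Big|\int w(t_0)\varphi_0\Big|=\Big|\int w_0\,\varphi(t_0)\Big|
\leq C\Big(\frac rz\Big)^\beta z^\beta[w_0]_{C^\beta}=Cr^\beta[w_0]_{C^\beta}.
\]
With \eqref{limit}, this is \eqref{persist}.

Now suppose only that $w$ solves the equation in
\[
Q'=(-3/4,0)\times(-15/16,15/16)
\]
and that $|w|\leq1$ there. Let $(t_0,x_1),(t_0,x_2)\in Q_{1/2}$. We may assume $r\leq1/8$. Choose $\chi\in C_c^\infty(-7/8,7/8)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-3/4,3/4]$. For $t_0-1/4\leq t\leq t_0$,
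\[
\frac{d}{dt}\int\chi\,w(t)\varphi(t_0-t)\,dx=\int a\chi'\big(w\varphi_x-w_x\varphi\big)\,dx.
\]
On the support of $\chi'$ we have $|x-x_0|\geq1/4$. By Caccioppoli's inequality, the norm of $w_x$ in $L^2((-1/2,0)\times(-7/8,7/8))$ is at most $C$. Hence \eqref{tail}, \eqref{evol}, and Lemma \ref{lem_pair} give
\[
\Big|\int w(t_0)\varphi_0\Big|\leq\|\varphi(1/4)\|_{L^1}+Cr^\beta\leq Cr^\beta.
\]
With \eqref{limit}, this is \eqref{holder}. Measurable coefficients are treated in Section \ref{app_meas}.
\end{proof}

\begin{proof}[Proof of part $(II)$]
Put
\[
\omega(y)=\exp\Big(\int_0^y\frac{\sigma}{a_*(\sigma)}\,d\sigma\Big),\qquad f=-\omega F'.
\]
The function $f$ is odd. The equality in \eqref{Fineq} gives $a_*f'=\beta\omega F$. Thus $f$ and $a_*f'$ are locally Lipschitz, and almost everywhere
\[
(a_*f')'=\beta\omega F'+\frac{y}{a_*}\beta\omega F=-\beta f+yf'.
\]
Let $\ell=\sqrt{-2t}$, so that $d\ell/dt=-1/\ell$. The last identity says that
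\begin{equation}\label{extremal}
w(t,x)=\ell^\beta f(x/\ell)
\end{equation}
is a weak solution of $w_t=(a_*(x/\ell)w_x)_x$ for $t<0$.

For $y>p$, write $u=y/\sqrt K$. Then $\omega$ is a constant multiple of $e^{u^2/2}$, so for some $c>0$,
\[
f(y)=c\int_0^\infty\sigma^{-\beta}(\sigma+u)e^{-\sigma^2/2-\sigma u}\,d\sigma.
\]
The substitution $\sigma\mapsto\sigma/u$ shows that $u^{-\beta}f(y)\to c\,\Gamma(1-\beta)$ as $y\to\infty$. Therefore a constant multiple of \eqref{extremal} has the stated properties.
\end{proof}

\begin{proof}[Uniqueness of the root and proof of part $(III)$]
By part $(I)$, the chosen root is admissible. By part $(II)$, no larger number is admissible. So every root of \eqref{root} equals $\beta_1(K)$.

By Lemma \ref{lem_infl}, $p/q$ is bounded on $[\delta,1)$ for each $\delta>0$. Hence $\beta=\beta_1(K)\to0$ as $K\to\infty$. Part $(III)$ of that lemma gives
\[
\sqrt K\,\beta=p\cdot\frac\beta q\longrightarrow\sqrt2\,x_*\cdot\sqrt{\frac2\pi}=\frac{2x_*}{\sqrt\pi}.\qedhere
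\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec_thm2}

\begin{proof}[Proof of part $(I)$]
We first recall the lower bound. Moser \cite{Moser} proved that if $A$ is symmetric and $\lambda I\leq A\leq\Lambda I$, then the parabolic Harnack inequality on fixed cylinders holds with constant $H=\exp(C(\Lambda+\lambda^{-1}))$. By Remark \ref{rem_scale}, we may take $\lambda=K^{-1/2}$ and $\Lambda=K^{1/2}$. The oscillation decreases by the factor $1-1/H$ when the cylinder shrinks by a fixed ratio. So $\beta_N(K)\geq c/H\geq e^{-C\sqrt K}$, with a larger $C$.

For the upper bounds, we may assume that $N=2$ and that $K$ is large. Define $L\geq3$ by
\[
K=4\big(1+(L+1)^4\big),
\]
and put $\ell=\sqrt{-2t}$, $y_0=(L+1)e_1$, and $\nabla^\perp=(-\partial_2,\partial_1)$.

\medskip
\textbf{STEP 1.} An exponentially small eigenvalue.

Let $\mu$ be the first Dirichlet eigenvalue of $-\Delta+y\cdot\nabla$ on $B_L\subset\R^2$, and let $g>0$ be an eigenfunction. This operator is symmetric for the weight $e^{-|y|^2/2}$. Using $\min\{1,L-|y|\}$ in the Rayleigh quotient, we find
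\begin{equation}\label{mu}
\mu\leq\frac{\int_{|y|>L-1}e^{-|y|^2/2}dy}{\int_{|y|<L-1}e^{-|y|^2/2}dy}
=\frac1{e^{(L-1)^2/2}-1}\leq e^{-\frac14\sqrt K+CK^{1/4}}.
\end{equation}

\textbf{STEP 2.} An equation with a divergence-free drift.

Choose smooth functions $\chi$ and $\eta$ on $\R$, with bounded derivatives, as follows. The function $\chi$ is odd, $|\chi|\leq1$, and $\chi=1$ on $[1,\infty)$. The function $\eta$ satisfies $|\eta|\leq L+1$, and $\eta(\sigma)=\sigma$ on $[-L,L]$. Set
\[
\psi(t,x)=(L+1)\,\chi(x_1/\ell)\,\eta(x_2/\ell),\qquad\text{so that}\quad|\psi|\leq(L+1)^2.
\]
Let $R=3(L+1)$. In $(-1,0)\times B_R$, with zero lateral data, consider
\begin{equation}\label{drift}
w_t=\dv\big(\nabla w+\psi\nabla^\perp w\big)
=\Delta w+\partial_2\psi\,\partial_1w-\partial_1\psi\,\partial_2w.
\end{equation}
The coefficients are smooth for $t<0$. The moving disc
\[
\mathcal D_t=\{x:|x-\ell y_0|<L\ell\}
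\]
has its closure in $B_R\cap\{x_1>0\}$ for $-1\leq t<0$. On this disc $\psi=(L+1)x_2/\ell$, so \eqref{drift} reads $w_t=\Delta w+\ell^{-1}y_0\cdot\nabla w$. The function
\[
v(t,x)=\ell^\mu g(y-y_0),\qquad y=x/\ell,
\]
vanishes on $\partial\mathcal D_t$ and solves the same equation, because
\[
v_t-\Delta v-\ell^{-1}y_0\cdot\nabla v
=\ell^{\mu-2}\big(-\mu g+(y-y_0)\cdot\nabla g-\Delta g\big)=0.
\]

Take initial data $w(-1,\cdot)\in C_c^\infty(B_R)$ that are odd in $x_1$, non-negative for $x_1\geq0$, and at least $v(-1,\cdot)$ on $\mathcal D_{-1}$. The solution $w$ is bounded, by the maximum principle. Since $\psi$ is odd in $x_1$, the equation is invariant under reflection in $x_1$. So $w$ stays odd, and hence $w\geq0$ for $x_1\geq0$. Comparison on the moving disc now gives $w\geq v$ there. In particular,
\begin{equation}\label{lower}
w(t,\ell y_0)-w(t,0)\geq g(0)\,\ell^\mu\quad\text{for }-1<t<0.
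\end{equation}

\textbf{STEP 3.} A symmetric matrix for the same solution.

Let $e=\nabla w/|\nabla w|$, with $e=e_1$ where $\nabla w=0$. Let $e^\perp$ be its rotation by $\pi/2$. In the frame $(e,e^\perp)$, define
\[
A=\begin{pmatrix}1&\psi\\\psi&1+2\psi^2\end{pmatrix}.
\]
Then $A$ is measurable and symmetric, and $A\nabla w=\nabla w+\psi\nabla^\perp w$. Thus $w$ solves \eqref{eq}. The determinant of $A$ is $1+\psi^2$ and its trace is $2(1+\psi^2)$, so
\[
\tfrac12I\leq A\leq2(1+\psi^2)I\leq\tfrac K2I.
\]
By \eqref{lower}, this solution violates \eqref{holder} for every $\beta>\mu$ and every constant. Remark \ref{rem_scale} and \eqref{mu} give the bound on $\beta_2(K)$.

\medskip
\textbf{STEP 4.} Scalar coefficients.

We use the following theorem of Marino and Spagnolo \cite{MS}. There is a dimensional constant $c_0\geq1$ such that every measurable symmetric field $M(x)$ on $B_R$ with $\lambda I\leq M\leq\Lambda I$ is a $G$-limit of scalar coefficients $a_n(x)\in[\lambda/c_0,c_0\Lambda]$. In particular, the inverses of the Dirichlet operators $-\dv(a_n\nabla)$ converge strongly in $L^2$ to the inverse of $-\dv(M\nabla)$. By the Trotter--Kato theorem, the semigroups also converge strongly.

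Suppose that \eqref{holder} holds, with an exponent $\beta$ and a fixed constant, for all scalar coefficients in $[1/(2c_0),c_0K/2]$. Consider Dirichlet problems in $(-1,0)\times B_R$ with the initial data of Step 2. All their solutions are bounded by $\|w(-1,\cdot)\|_{L^\infty}$. By the semigroup convergence, the resulting H\"older bound passes to every symmetric coefficient between $\frac12I$ and $\frac K2I$ that is piecewise constant in time.

Let $A_n$ be the time averages of the matrix $A$ of Step 3 over dyadic intervals of length $2^{-n}$, and let $w_n$ be the corresponding solutions. We have $\nabla w\in L^2((-1,0)\times B_R)$, and the energy inequality gives
\[
\sup_t\|w_n(t)-w(t)\|_{L^2}\leq C\|(A_n-A)\nabla w\|_{L^2_{t,x}}\longrightarrow0.
\]
So the bound passes to $w$, and \eqref{lower} forces $\beta\leq\mu$. Thus $\beta_2^{sc}(c_0^2K)\leq\mu$, which completes the proof.
\end{proof}

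\begin{proof}[Proof of part $(II)$]
The case $K=1$ is trivial. For $K>1$, Remark \ref{rem_scale} lets us write $A=I+E$, where $E$ is symmetric and its operator norm is at most
\[
k=\frac{K-1}{K+1}=\frac{K-1}2+O\big((K-1)^2\big).
\]
We must show that $\beta_N=1-c_Nk+O(k^2)$ for small $k$.

\medskip
\textbf{STEP 1.} Similarity variables.

Given $(t_0,x_0)$, put
\[
\ell=e^{-\tau}=\sqrt{2(t_0-t)},\qquad y=(x-x_0)/\ell,\qquad v(\tau,y)=w(t,x).
\]
For a bounded solution on the whole space, \eqref{eq} becomes
\begin{equation}\label{sim}
v_\tau=\Delta v-y\cdot\nabla v+\dv(E\nabla v).
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(\gamma)$. Write
\[
v=m(\tau)+\xi(\tau)\cdot y+h(\tau,y),
\]
where $h$ is orthogonal to the affine functions. The Hermite expansion gives
\[
\|v-m\|^2=|\xi|^2+\|h\|^2,\quad
\|\nabla v\|^2=|\xi|^2+\|\nabla h\|^2,\quad
\|\nabla h\|^2\geq2\|h\|^2.
\]
It also gives $\|\,|y|u\|\leq C\|\nabla u\|$ when $\int u\,d\gamma=0$. For such $u$ and any vector field $X$, we therefore have
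\begin{equation}\label{ibp}
\int u\dv X\,d\gamma=\int X\cdot(yu-\nabla u)\,d\gamma=O\big(\|X\|\,\|\nabla u\|\big).
\end{equation}
Test \eqref{sim} with $\xi\cdot y$ and with $h$. Using \eqref{ibp} and Young's inequality, we get
\begin{equation}\label{modes}
\frac12\frac{d}{d\tau}|\xi|^2=-|\xi|^2+J+R_1,\qquad
\frac12\frac{d}{d\tau}\|h\|^2=-\|\nabla h\|^2+R_2,
\end{equation}
where
\[
J=\int E\xi\cdot\big((\xi\cdot y)y-\xi\big)\,d\gamma
\]
and, for small $k$,
\begin{equation}\label{rem}
|R_1|+|R_2|\leq Ck\big(|\xi|+\|\nabla h\|\big)\|\nabla h\|
\leq C_1k^2|\xi|^2+\tfrac14\|\nabla h\|^2.
\end{equation}
By rotation invariance of $\gamma$, we have $|J|\leq c_Nk|\xi|^2$.

\medskip
\textbf{STEP 2.} The lower bound for $\beta_N$.

Let $w$ solve \eqref{eq} in $Q_1$, with $|w|\leq1$. Take $\chi\in C_c^\infty(B_{7/8})$ with $\chi=1$ on $B_{3/4}$. Then $W=\chi w$ satisfies
\[
W_t=\dv(A\nabla W+X)+Y,\qquad X=-wA\nabla\chi,\quad Y=-A\nabla w\cdot\nabla\chi.
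\]
The terms $X$ and $Y$ vanish on $B_{3/4}$. By Caccioppoli's inequality, they are bounded in $L^2((-1/2,0)\times\R^N)$.

Fix $(t_1,x_0)\in Q_{1/2}$ and $r\leq1/4$, and put $t_0=t_1+r^2/2$. Apply Step 1 to $W$ for $r\leq\ell\leq1/4$. Only times in $(-1/2,t_1]$ are involved. Equation \eqref{sim} acquires the terms $\dv(\ell X)+\ell^2Y$, which are supported in $|y|\geq1/(4\ell)$. Put $\delta^2=\|X\|^2+\|Y\|^2$. Then
\[
\delta^2\leq C\ell^{-N}e^{-1/(32\ell^2)}\int\big(|X|^2+Y^2\big)\,dx.
\]
Since $d\tau=\ell^{-2}dt$, it follows that $\int e^{2\tau}\delta^2d\tau\leq C$.

By \eqref{ibp}, the new terms add at most
\[
C\delta\|\nabla v\|\leq k^2\|\nabla v\|^2+Ck^{-2}\delta^2
\]
to the sum of the two equations in \eqref{modes}. With $\beta_-=1-c_Nk-(C_1+1)k^2$, we obtain
\[
\frac12\frac{d}{d\tau}\|v-m\|^2\leq-\beta_-\|v-m\|^2+Ck^{-2}\delta^2.
\]
Integrating from $\ell=1/4$ to $\ell=r$ gives $\|v-m\|\leq C(k)r^{\beta_-}$ at time $t_1$. Hence
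\[
r^{-N}\int_{B_r(x_0)}|w(t_1,x)-m|^2dx\leq C(k)r^{2\beta_-}.
\]
By Campanato's criterion, $\beta_-$ is admissible.

\medskip
\textbf{STEP 3.} The upper bound for $\beta_N$.

Take $(t_0,x_0)=(0,0)$. For almost every $y$, let
\[
n(y)=\frac{y_1y-e_1}{|y_1y-e_1|}.
\]
Let $S(y)$ be the reflection in a hyperplane that exchanges $e_1$ and $n(y)$, with $S=I$ where $n=e_1$. Choose $E=kS(y)$, which is symmetric and has norm $k$.

Let $w$ be the bounded solution on $(-1/2,0)\times\R^N$ with $w(-1/2,x)=\sgn x_1$. The problem is invariant under $x_j\mapsto-x_j$ for $j\geq2$. So $\xi$ is parallel to $e_1$, and therefore $J=c_Nk|\xi|^2$. With $\beta_+=1-c_Nk+C_1k^2$, \eqref{modes} and \eqref{rem} give
\[
\frac12\frac{d}{d\tau}\big(|\xi|^2-\|h\|^2\big)
\geq-\beta_+|\xi|^2+\tfrac34\|\nabla h\|^2
\geq-\beta_+\big(|\xi|^2-\|h\|^2\big).
\]
At $\tau=0$ we have $|\xi|^2=2/\pi>1-2/\pi=\|h\|^2$. Thus $|\xi|\geq c\ell^{\beta_+}$ for all $\ell\leq1$.

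If $\beta$ is admissible, then $[w(t,\cdot)]_{C^\beta(\R^N)}$ stays bounded as $t\uparrow0$. So
\[
|\xi|=\Big|\int y\,\big(v(\tau,y)-v(\tau,0)\big)\,d\gamma\Big|\leq C\ell^\beta.
\]
Hence $\beta\leq\beta_+$, and we conclude that $\beta_-\leq\beta_N(K)\leq\beta_+$.
\end{proof}

\section{Appendix}

\subsection{Part $(I)$ of Theorem \ref{thm1} for measurable coefficients}\label{app_meas}

Extend $a$ by $1$ to $\R^2$ and mollify it. The resulting $a_n$ are smooth with bounded derivatives, take values in $[1,K]$, and converge to $a$ almost everywhere.

Let $w$ be a weak solution in $Q_1$ with $|w|\leq1$. By Caccioppoli's inequality, $w_x\in L^2(Q')$. Let $v_n$ be the energy solution of
\[
\partial_tv_n-(a_n\partial_xv_n)_x=\big((a_n-a)w_x\big)_x\quad\text{in }Q',
\]
with zero data on the parabolic boundary. Then
\[
\sup_t\|v_n(t)\|_{L^2}\leq C\|(a_n-a)w_x\|_{L^2(Q')}\longrightarrow0.
\]
The function $w_n=w+v_n$ solves the equation with coefficient $a_n$. It is smooth in $Q'$, and $|w_n|\leq1$ by the weak maximum principle. Section \ref{sec_thm1} gives \eqref{holder} for $w_n$, uniformly in $n$. Since $w$ is continuous, it also satisfies \eqref{holder}.

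For \eqref{persist}, solve the Cauchy problem with coefficient $a_n$ and data $w_0$. These solutions are uniformly bounded, and their derivatives in $x$ are bounded in $L^2_{loc}$. By Nash's estimate, a subsequence converges locally uniformly for $t>0$ to a bounded weak solution with coefficient $a$ and data $w_0$. Such a solution is unique (see Aronson \cite{Ar}), and \eqref{persist} passes to the limit.\qed

\subsection{Proof of Corollary \ref{cor}}

Rescaling \eqref{holder} gives
\[
|w(t,x)-w(t,y)|\leq CR^{-\beta}\|w\|_{L^\infty(Q_R)}|x-y|^\beta\quad\text{in }Q_{R/2}.
\]
Under the assumption of $(I)$, letting $R\to\infty$ gives $w_x=0$, and then $w_t=0$. The solution \eqref{extremal} shows that $O(R^\beta)$ is not enough.

For $(II)$, the function $w=U_x$ is a weak solution of $w_t=(aw_x)_x$, so Theorem \ref{thm1} applies. To see sharpness, take $f$ and $\ell$ from \eqref{extremal}, and set
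\[
U(t,x)=\ell^{1+\beta}\Big(\int_0^{x/\ell}f(y)\,dy-\frac{f'(0)}{1+\beta}\Big).
\]
Then $U_x$ is the solution \eqref{extremal}. Hence $U_t-a_*(x/\ell)U_{xx}$ does not depend on $x$, and it vanishes at $x=0$. So $U$ solves the equation, while $U_x(t,\cdot)$ tends to a non-zero multiple of $\sgn(x)|x|^\beta$ as $t\uparrow0$.\qed

\end{document}
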